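\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[hscale=0.72,vscale=0.77,centering]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\tA}{\widetilde A}
\newcommand{\hF}{\widehat F}
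\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title[Thresholds in positive characteristic]
{The ascending chain condition for log canonical thresholds on smooth
varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14B05; Secondary 14E18, 13A18, 13A35.}
\keywords{Log canonical thresholds, arc spaces, valuations, Cartier operator}

\begin{abstract}
We prove Shokurov's ascending chain condition for log canonical thresholds on
smooth varieties and local complete intersections, in every dimension and every
positive characteristic. We also show that, on smooth varieties, log canonicity
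is detected by jets of bounded order. The role of log resolutions is taken by a
polyhedrality theorem for the log discrepancy function.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Musta\c t\u a and Ein--Lazarsfeld--Musta\c t\u a
\cite{Mus02,ELM04}, log discrepancies have been understood as codimensions in
arc spaces. This dictionary does not depend on the characteristic. Zhu
\cite{Zhu} extended the jet formula for log canonical thresholds to perfect
fields. De Fernex and Docampo \cite{dFD} deduced from their computation of the
differentials on the arc space that, over any perfect field, the Mather log
discrepancy of a divisor is both the embedding dimension and the jet codimension
of its maximal divisorial arc.

The dictionary does not say which of the infinitely many divisors, or jet
schemes, have to be examined. In characteristic zero a log resolution answers
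this question, and the finiteness theorems of the subject start from there. The
purpose of this paper is to prove such theorems in characteristic $p>0$.

In this introduction, varieties are defined over algebraically closed fields of
a fixed characteristic $p>0$. An \emph{$\R$-ideal} on a smooth variety $X$ is a
formal product $\fa=\prod\fa_l^{c_l}$ of nonzero ideals with positive real
exponents. We write $A(E)$ for the log discrepancy of a prime divisor $E$ over
$X$. The pair $(X,\fa)$ is \emph{log canonical} at a point $x$ if
$A(E)\ge\sum c_l\ord_E(\fa_l)$ for every $E$ whose center contains $x$. In this
case, for a second $\R$-ideal $\fb$ vanishing at $x$, one sets
\[
 \lct_x(X,\fa;\fb):=\sup\{t\ge0\mid (X,\fa\fb^t)
 \text{ is log canonical at }x\}.
\]
The global threshold is the infimum of these numbers over the closed points.

\begin{introtheorem}[Ascending chain condition]\label{th:A}
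Fix $p$, an integer $n$, and a set $I$ of positive real numbers satisfying the
descending chain condition. Neither of the following sets contains an infinite
strictly increasing sequence:
\begin{enumerate}
\item the set of thresholds $\lct(X,\fa;\fb)$, global or at a closed point,
where $X$ is smooth of dimension $n$ and the exponents of $\fa$ and $\fb$ are
in $I$;
\item the set of log canonical thresholds of ideals on normal, log canonical,
local complete intersection varieties of dimension $n$.
\end{enumerate}
\end{introtheorem}

The ascending chain condition was conjectured by Shokurov \cite{Sho92}. In
characteristic zero, Theorem~\ref{th:A} is due to de Fernex, Ein and
Musta\c t\u a \cite{dFEM10,dFEM11}, following \cite{dFM09,Kol08}, and the
conjecture was proved for arbitrary singularities by Hacon, M\textsuperscript{c}Kernan
and Xu \cite{HMX}. In positive characteristic, the closest results are Birkar's
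theorem for divisors on threefolds with $p>5$ \cite{Bir16}, Ishii's comparisons
with characteristic zero in low dimension \cite{Ish24,Ish25}, and Sato's
analogue for $F$-pure thresholds \cite{Sat17,Sat18}. We do not treat arbitrary
singular ambient varieties.

The second result bounds the part of the arc space that is needed to test log
canonicity. We denote by $Y_m$ the $m$-th jet scheme of a scheme $Y$.

\begin{introtheorem}[Jets of bounded order]\label{th:B}
Given $p$, $n$ and a real number $t>0$, there is a number $\ell$ such that the
following are equivalent for every smooth $n$-dimensional variety $X$ and every
nonzero ideal $\fa$, defining a subscheme $Y\subset X$.
\begin{enumerate}
\item The pair $(X,\fa^t)$ is log canonical.
\item $A(E)\ge t\ord_E(\fa)$ for every prime divisor $E$ over $X$ with
$A(E)\le\ell$, that is, for every $E$ at whose maximal divisorial arc the arc
space has embedding dimension at most $\ell$.
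\item $\dim Y_m\le(m+1)(n-t)$ for all $m\le\ell/t$.
\end{enumerate}
\end{introtheorem}

For characteristic zero, see Musta\c t\u a and Nakamura \cite{MN}. Bounds of
this kind in arbitrary characteristic are the subject of Ishii's finite
determination conjecture \cite{Ish18}, which concerns the finer invariant given
by the minimal log discrepancy.

Both theorems rest on a finiteness property of the log discrepancy function. We
state it here for affine space, where $A$ is extended to all divisorial
valuations of the function field by
$A(c\ord_E)=c(1+\ord_E(dx_1\wedge\dots\wedge dx_n))$.

\begin{introtheorem}[Polyhedrality]\label{th:C}
Let $f_1,\dots,f_s$ be nonzero polynomials of degree at most $d$ in $n$
variables. Consider the points
\[
 (v(f_1),\dots,v(f_s),a)\in\Q^{s+1},\qquad a\ge A(v),
\]
where $v=c\ord_E$ with $c\in\Q_{\ge0}$. They are the rational points of a finite
union of rational polyhedral cones. For fixed $p,n,d,s$, only finitely many such
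unions occur.
\end{introtheorem}

The general statement, Theorem~\ref{th:poly}, allows arbitrary function fields
and imperfect ground fields, and this generality is needed for the induction on
the dimension. The idea is the following. Suppose that one has to go up to a
large degree $\lambda$ in order to find a function whose initial form with
respect to $v$ is transcendental over the previous ones. The initial forms of
smaller degree then generate a large field $\kappa$, so large that the graded
field of $v$ has \emph{bounded} degree over $\kappa$. Since the Cartier operator
divides degrees by $p$, there is a direction in which $v$ can be decreased at a
cost $O(1/\lambda)$ in log discrepancy. By induction, the optimal cost belongs
to a finite set, and so it is not positive. Thus $v$ can be replaced by a
valuation of bounded complexity.

To deduce Theorem~\ref{th:A} we use limits of ideals, as in
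\cite{dFM09,Kol08,dFEM10}. A convexity argument replaces the connectedness
theorem used in characteristic zero.

Several tools come from earlier work. The formula for log discrepancies in terms
of $p^{-1}$-linear maps is due to Cascini, Musta\c t\u a and Schwede, and was
extended to real valuations by Canton \cite{Can}; Temkin's K\"ahler seminorm
\cite{Tem16} is a related construction. The contraction of degrees by the
Cartier operator is used in \cite{And00,BMS}. Our descent on $\lambda$ is
analogous to the use of key polynomials \cite{Mac36}, and the passage to a
bounded problem of lower dimension follows the spirit of \cite{HMX}.
Lemma~\ref{l:PL} is related to \cite{BG84,Duc12}, and the filtration in
Lemma~\ref{l:sum} is the one used in \cite{XZ}.

Sections~\ref{s:gen}--\ref{s:filt} contain general facts about valuations.
Theorem~\ref{th:C} is a special case of Theorem~\ref{th:poly}, which is proved
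in Section~\ref{s:descent}. Sections~\ref{s:formal} and~\ref{s:places} draw
consequences for power series, and Theorems~\ref{th:A} and~\ref{th:B} are proved
in Section~\ref{s:limits}. Resolution of singularities is used only in dimension
two.

\section{Conventions}

All rings have characteristic $p$, and $q=p^e$ denotes a power of $p$. Our
Noetherian rings are $F$-finite and contain an infinite field. The
\emph{$p$-rank} of a field is defined by $[K:K^p]=p^{\rk K}$. By \cite{Kun76},
an $F$-finite Noetherian domain $S$ is excellent, and its primes $P$ satisfy
\begin{equation}\label{e:kunz}
 \rk\Frac S=\rk\Frac(S/P)+\operatorname{ht}P.
\end{equation}

Unless another meaning is specified, $S$ is a Noetherian domain and $K$ is a
finitely generated extension of $\Frac S$. The case where $S$ is a field is
allowed. Valuations are real valued, possibly trivial, except where a different
value group is indicated. They are topologized by pointwise convergence. A
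valuation on $K$ is \emph{over $S$} if it is nonnegative on $S$. By taking the
affine charts of a projective model, one finds finitely many $S$-algebras of
finite type with fraction field $K$ such that every valuation over $S$ is over
one of them. This often allows us to assume that $K=\Frac S$.

A valuation over $S$ is \emph{divisorial} if it is a positive real multiple of
$\ord_P$, where $P$ is a height one prime of a normal $S$-algebra of finite type
with fraction field $K$. It is \emph{$\Q$-divisorial} if it is either trivial,
or divisorial with rational values. For a multi-index $I$, the notation $I<q$
means that all entries are in $\{0,\dots,q-1\}$.

\section{Generalities on log discrepancies}\label{s:gen}

A \emph{Cartier map} on $K$ is a nonzero additive map $\varphi\colon K\to K$
such that $\varphi(f^pg)=f\varphi(g)$. Every other Cartier map is of the form
$\varphi(u\,\cdot)$ with $u\in K^\times$. If $x=(x_1,\dots,x_N)$ is a $p$-basis
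of $K$, then every $g$ has a unique expression $g=\sum_{I<p}g_I^px^I$. We call
the $g_I$ the \emph{components} of $g$, and denote by $\cC_x$ the Cartier map
$g\mapsto g_{(p-1,\dots,p-1)}$.

\begin{definition}
The \emph{log discrepancy} of a valuation $v$ with respect to $\varphi$ is
\[
 A(v)=A_\varphi(v):=\frac1{p-1}\sup\{v(g)-p\,v(\varphi g)\mid \varphi g\ne0\}
 \in\R\cup\{\infty\}.
\]
\end{definition}

This function is homogeneous and lower semicontinuous, and it vanishes at the
trivial valuation. If $K=\Frac B$, it suffices to take $g\in B$ in the
supremum. The definition gives
\begin{gather}
 A_{\varphi(u\,\cdot)}(v)=A_\varphi(v)-\frac{v(u)}{p-1},\label{e:twist}\\
 q\,v(\varphi^eg)\ge v(g)-(q-1)A_\varphi(v),\label{e:iterate}\\
 A_{\cC_x}(v)\ge v(x_1)+\dots+v(x_N).\label{e:basis}
\end{gather}
Equality holds in \eqref{e:basis} if $v(g)=\min_Iv(g_I^px^I)$ for all $g$.

A regular local ring $\cO$ has a $p$-basis $x$ formed by a regular system of
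parameters and lifts of a $p$-basis of the residue field, and $\cC_x$ generates
$\Hom(F_*\cO,\cO)$ over $F_*\cO$. Equality holds in \eqref{e:basis} for the
monomial valuations in these parameters. In particular, let $\cO$ be a discrete
valuation ring with valuation $v$, and write $\varphi=\cC_x(u\,\cdot)$. Then
$A(v)=1-\delta$ with $\delta=v(u)/(p-1)$, and
\begin{equation}\label{e:dvr}
 \min v\big(\varphi^e(g\cO)\big)
 =\Big\lfloor\frac{v(g)+(q-1)\delta}q\Big\rfloor\le\delta
 \qquad\text{for $g\ne0$ and $e\gg0$.}
\end{equation}
On a normal model of $K$ we thus obtain a $\Q$-divisor
$\Delta_\varphi:=\sum_E(1-A(\ord_E))E$ such that $(p-1)\Delta_\varphi$ is
integral.

If $x$ is a system of local coordinates on a smooth variety over an
algebraically closed field, then $\cC_x$ is the Cartier operator on top forms,
written in the basis $dx=dx_1\wedge\dots\wedge dx_n$. The invariance of this
operator gives $A_{\cC_x}(\ord_E)=1+\ord_E(dx)$, which is the usual log
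discrepancy (see \cite{Can}).

\begin{lemma}\label{l:orth}
If $A(v)<\infty$, then for every $\eps>0$ there is a $p$-basis $x$ of $K$ such
that, for all $q$ and all $g=\sum_{I<q}g_I^qx^I$, we have
$v(g_I^qx^I)\ge v(g)-q\eps$.
\end{lemma}

\begin{proof}
Every $K^p$-linear form on $K$ can be written as $g\mapsto\varphi(ug)^p$. Hence
$v(Tg)-v(g)$ is bounded below for every $K^p$-linear map $T$ between subspaces
of $K$. Choose a tower $K^p=K_0\subset\dots\subset K_N=K$ of extensions of
degree $p$. Let $\partial$ be a nonzero $K_{i-1}$-derivation of $K_i$, and
choose $x_i\in K_i$ such that $v(\partial x_i)-v(x_i)$ is within $\eta$ of the
infimum of this expression. Then $T=(x_i/\partial x_i)\partial$ lowers values by
at most $\eta$, and $Tx_i^l=lx_i^l$. The projection of $K_i$ onto
$K_{i-1}x_i^l$ is $1-(T-l)^{p-1}$, so it lowers values by at most $(p-1)\eta$.
For small $\eta$ we get $v(g_I^px^I)\ge v(g)-\eps$ when $q=p$. Iterating $e$
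times gives a loss of at most $(1+p+\dots+p^{e-1})\eps$.
\end{proof}

\begin{lemma}\label{l:discrete}
A nontrivial discrete valuation $v$ over $S$ with $A(v)<\infty$ is divisorial.
\end{lemma}

\begin{proof}
Since $v$ is discrete, Lemma~\ref{l:orth} with $\eps$ small gives an orthogonal
basis of $K$ over $K^p$. Hence the residue field $L$ of $v$ has $p$-rank
$\rk K-1$. By the dimension inequality, we can replace $S$ by a normal
$S$-algebra of finite type in the valuation ring, with fraction field $K$, such
that $L$ is algebraic over the residue field of the center $P$ of $v$. The
$p$-rank does not increase in algebraic extensions, so
$\operatorname{ht}P=1$ by \eqref{e:kunz}.
\end{proof}

\begin{lemma}\label{l:complete}
Suppose that $A_\varphi(v)<\infty$, and let $K_v$ be the completion of $K$.
\begin{enumerate}
\item A $p$-basis of $K$ is a $p$-basis of $K_v$. The map $\varphi$ extends
continuously to $K_v$, and $A_\varphi(v)$ is unchanged.
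\item If $v$ dominates a normal Noetherian local ring $\cO$ with fraction field
$K$, then $\widehat\cO\to K_v$ is injective. Thus restriction identifies the
valuations of finite log discrepancy dominating $\widehat\cO$ with those
dominating $\cO$, and it preserves log discrepancies.
\end{enumerate}
\end{lemma}

\begin{proof}
The component maps are continuous, which gives (1). Since
$F_*\widehat\cO=F_*\cO\otimes\widehat\cO$, a $p$-basis of $K$ is also a
$p$-basis of the Noetherian domain $\widehat\cO\otimes_\cO K$. Let $Q$ be the
kernel of the map from this ring to $K_v$. By (1), the components of an element
of $Q$ are in $Q$. Hence $Q=Q^2$, and $Q=0$. The last assertion follows from
(1), applied to $K\subset\Frac\widehat\cO\subset K_v$.
\end{proof}

\section{Approximation by divisors}

Canton \cite{Can} compared the log discrepancies of real and divisorial
valuations assuming the existence of log resolutions. We need an unconditional
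comparison.

\begin{proposition}\label{p:approx}
Let $v$ be a nontrivial valuation over $S$ with $A(v)<\infty$. For every finite
set $G\subset K^\times$ and every $\eps>0$, there is a divisorial valuation $w$
over $S$ such that $A(w)\le A(v)+\eps$ and $|w(g)-v(g)|\le\eps$ for $g\in G$.
\end{proposition}

\begin{proof}
We may assume that $K=\Frac S$. We first ignore the condition on $A$. Choose $t$
with $v(t)>0$ and a large integer $l$, and set
$a_g=\lfloor l\,v(g)/v(t)\rfloor$. The normalization of
\[
 S\big[\,t,\ g^l/t^{a_g},\ t^{a_g+1}/g^l\ \big|\ g\in G\,\big]
\]
lies in the valuation ring of $v$, so it has a height one prime containing $t$.
The associated valuation $v'$, scaled so that $v'(t)=v(t)$, differs from $v$ on
$G$ by at most $v(t)/l$.

We now control $A$. Let $N=\rk K$. It suffices to obtain errors $O(\eps)$, with
constants depending only on $p$ and $N$. Choose $x$ as in Lemma~\ref{l:orth}. By
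\eqref{e:twist}, after enlarging $G$ and passing to numerators and denominators,
we may assume that $\varphi=\cC_x$ and $G\subset S$. Let $m_0=\max v(G)$.

There is a nonzero $h\in S$ such that the components of all elements of $S$ lie
in $h^{-1}S$. Then $M=h^{-2}S$ is stable under taking components. Each module
$M^\mu=\{g\in M\mid v(g)\ge\mu\}$ is finitely generated. The numbers
\[
 \mu=\frac{m-v(x^I)}q-\eps,\qquad 0\le m\le m_0,\quad q=p^e,\quad I<q,
\]
lie in a bounded interval. Apply the first paragraph to $G$, the $x_i$, and
generators of the modules indexed by a finite $\eps$-net of this interval. We
get a divisorial valuation $v'$ over $S$ that is $\eps$-close to $v$ on $G$ and
on the $x_i$, and satisfies $v'(M^\mu)\ge\mu-2\eps$ for all the above $\mu$.
Hence, if $g=\sum_{I<q}g_I^qx^I\in S$ and $v(g)\ge m$ with $0\le m\le m_0$, then
\begin{equation}\label{e:components}
 v'(g_I^qx^I)\ge m-(N+3)q\eps .
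\end{equation}

Let $g\mapsto\sum_J\partial^{(J)}g\cdot T^J$ be the Taylor homomorphism
$K\to K[\![T_1,\dots,T_N]\!]$ given by $x_i\mapsto x_i+T_i$. For $J<q$ we have
$x^J\partial^{(J)}g=\sum_I\binom IJg_I^qx^I$, and if $J\ne0$ we can choose
$q\le p|J|$. Pick $r_i\in\Q\cdot v'(K^\times)$ with
\[
 (N+3)p\eps\le r_i-v'(x_i)\le(N+4)p\eps,
\]
and put
\[
 w(g):=\inf_J\big(v'(\partial^{(J)}g)+J\cdot r\big).
\]
By \eqref{e:components}, we have $\min\{m,v'(g)\}\le w(g)\le v'(g)$ for $g$ and
$m$ as above. In particular $w\ge0$ on $S$, and $w$ is $\eps$-close to $v$ on
$G$.

The elements with $w(g)>-\infty$ form a ring. On this ring the infimum is
attained, because the values lie in a discrete group, and $w$ is multiplicative
by Gauss's lemma. So $w$ extends to a discrete valuation on $K$, which is
nontrivial if $t\in G$ and $\eps$ is small. The definition gives
$w(\partial^{(I)}g)\ge w(g)-I\cdot r$ for $g\in S$. Since
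$(\cC_xg)^p=\partial^{(p-1,\dots,p-1)}g$, we deduce from \eqref{e:basis} that
\[
 A(w)\le\sum r_i\le\sum v(x_i)+O(\eps)\le A(v)+O(\eps).
\]
Finally, $w$ is divisorial by Lemma~\ref{l:discrete}.
\end{proof}

\section{Initial forms}\label{s:initial}

Let $\nu\colon K^\times\to\Z^r$ be a surjective valuation, where $\Z^r$ is
ordered lexicographically. We say that $\nu$ is \emph{admissible} if the
differences $\nu(g)-p\,\nu(\varphi g)$ have a maximum, which we denote by
$(p-1)A(\nu)$. The trivial valuation and the valuations $\ord_E$ are admissible.

Let $L$ be the residue field of an admissible $\nu$. A choice of elements
$t_1,\dots,t_r$ whose values form the standard basis gives an identification
\[
 \gr_\nu K=L[T_1^{\pm1},\dots,T_r^{\pm1}],\qquad
 \ini(g)=\bar g\,T^{\nu(g)},
\]
where $\bar g$ is the residue of $g\,t^{-\nu(g)}$. Define
$\bar\varphi(\ini g)=\ini(\varphi g)$ if $g$ attains the above maximum, and
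$\bar\varphi(\ini g)=0$ otherwise. This extends to a Cartier map $\bar\varphi$
on $\bar K:=L(T_1,\dots,T_r)$. The \emph{residue} of $\varphi$ is the Cartier
map on $L$ given by
\[
 \psi(a):=\bar\varphi\big(a\,T^{(p-1)A(\nu)}\big).
\]
Two facts follow directly from the definitions. First, every valuation $w$ on
$\bar K$ satisfies
\begin{equation}\label{e:restrict}
 A_\psi(w|_L)+A(\nu)\cdot w(T)\le A_{\bar\varphi}(w),
\end{equation}
where $w(T)=(w(T_1),\dots,w(T_r))$. Second, if $w\colon L^\times\to\Z$ is
admissible for $\psi$, then the composite valuation
$g\mapsto(\nu(g),w(\bar g))$ is admissible, with log discrepancy
$(A(\nu),A_\psi(w))$. The residue of $\varphi$ along the composite is the
residue of $\psi$ along $w$.

\begin{lemma}\label{l:perturb}
Let $v=\ord_E$ be a divisorial valuation over $S$, and let $w$ be a
$\Q$-divisorial valuation on its residue field, over the image of $S$. Let
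$G\subset K^\times$ be finite. For every small rational $s>0$ there is a
$\Q$-divisorial valuation $v_s$ over $S$ with
\[
 v_s(g)=v(g)+s\,w(\bar g)\quad(g\in G),\qquad A(v_s)=A(v)+sA_\psi(w).
\]
Moreover, if some elements of $G$ have algebraically independent initial forms
over a subfield of $S$ with respect to $\nu=(v,w)$, then the same is true with
respect to $v_s$.
\end{lemma}

\begin{proof}
If $w$ is trivial, take $v_s=v$. Otherwise we may assume that $w$ has value
group $\Z$. Choose a normal $S$-algebra of finite type in the valuation ring of
$\nu$, with fraction field $K$, on which $v$ and $\nu$ have distinct centers,
and such that the residue field of $\nu$ is algebraic over that of its center.
By \eqref{e:kunz}, the centers have heights one and two.

Apply resolution of excellent surfaces \cite{Lip78}, followed by embedded
resolution of curves, to the local ring at the center of $\nu$. We obtain a
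two-dimensional regular local ring dominated by $\nu$, with parameters
$z_1,z_2$, such that $v=\ord_{z_1}$ and the divisors $\Delta_\varphi$ and
$\divi(g)$, for $g\in G$, are supported on $z_1z_2=0$. Write
$\varphi=\cC(u\,\cdot)$, where $\cC$ is defined by a $p$-basis of this ring
containing $z_1,z_2$. Then $u$ and the elements of $G$ are units times Laurent
monomials in $z_1,z_2$.

Let $\ell_s(a,b)=a+sb$, and let $v_s$ be the monomial valuation with weights
$\ell_s(\nu(z_i))$, which are positive for small $s$. It agrees with
$\ell_s\circ\nu$ on units times monomials. For both $\nu$ and $v_s$, the log
discrepancy is the value of $z_1z_2$ minus $1/(p-1)$ times the value of $u$.
Hence $A(v_s)=\ell_s(A(\nu))$. For both valuations, $\ini z_1$ and $\ini z_2$
are algebraically independent over the residue field of the local ring, and the
initial forms of the elements of $G$ are given by the same monomials. This
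proves the last assertion.
\end{proof}

\section{Valuations from filtrations}\label{s:filt}

In this section $B\subset K$ is a ring, not necessarily Noetherian, such that
$\varphi(B)\subset B$. We assume that $B$ contains a Noetherian domain $B_0$
with fraction field $K$. A \emph{filtration} is a function
$F\colon B\to\R\cup\{\infty\}$, infinite exactly at $0$, such that
\[
 F(1)=0,\qquad F(f-g)\ge\min\{F(f),F(g)\},\qquad F(fg)\ge F(f)+F(g).
\]
It has \emph{slope at most $a$} if $pF(\varphi g)\ge F(g)-(p-1)a$ for all
$g\in B$. We set
\[
 \hF(b):=\lim_{m\to\infty}\frac{F(b^m)}m,\qquad
 F^*(b):=\sup_{g\in B\setminus0}\ \liminf_{m\to\infty}\frac{\hF(b^mg)}m .
\]

\begin{proposition}\label{p:filt}
If $F$ has slope at most $a$, then there is a valuation $v$ on $K$ with $v\ge F$
on $B$ and $A(v)\le a$. More precisely, there is a nonzero $b_0\in B$ with
$F^*(b_0)<\infty$ such that, for every nonzero $b\in b_0B$ with $F^*(b)<\infty$,
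one can also arrange that $v(b)\le F^*(b)+1$.
\end{proposition}

\begin{proof}
\emph{Step 1: a test element.} We recall why there is a nonzero $h\in B$ with
the following property:
\begin{equation}\label{e:test}
 \text{for every nonzero $g\in B$ there is $e\ge1$ with $h\in\varphi^e(gB)$.}
\end{equation}
We may assume that $g\in B_0$. Choose $h_1$ such that $B_0[1/h_1]$ is regular
and $\varphi$ generates its $p^{-1}$-linear maps. Regular rings are strongly
$F$-regular, so $\varphi^e(gB_0)$ contains a power of $h_1$ for large $e$. Fix
$m_0$ with $h_1^{m_0}\in\varphi(B_0)$. If a $B_0$-submodule of $K$ contains
$h_1^m$, then its image under $\varphi$ contains
$h_1^{\lceil m/p\rceil+m_0}$. So we can take $h=h_1^{2m_0+1}$.

\emph{Step 2: finiteness.} Suppose that $\varphi^e(bz)=z\ne0$ with $b,z\in B$.
Iterating gives $\varphi^{em}(b^{(q^m-1)/(q-1)}z)=z$, and letting $m\to\infty$
in the slope inequality yields
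\begin{equation}\label{e:fixed}
 \hF(b)\le(q-1)(F(z)+a).
\end{equation}
Choose $g_0\in h^pB$ with $u_0:=\varphi(g_0)\ne0$, and put $b_0=g_0u_0^{p-2}$
and $z_0=u_0^2$. Both are divisible by $h$, and $\varphi(b_0z_0)=z_0$. Given a
nonzero $g\in B$, apply \eqref{e:test} to $gz_0$ and multiply by $z_0/h$. This
gives $b_1\in gB$ and $e\ge1$ with $\varphi^e(b_1z_0)=z_0$. For every $e'$ and
$m=p^e(p^{e'}-1)/(p-1)$ we then have $\varphi^{e+e'}(b_1b_0^mz_0)=z_0$. By
\eqref{e:fixed} and the superadditivity of $\hF$, it follows that
$\hF(g)<\infty$ and that $F^*(b_0)\le(p-1)(F(z_0)+a)$.

\emph{Step 3: finitely many inequalities.} Let $\mathcal M$ be the compact space
of semivaluations $\xi\colon B\to\R\cup\{\infty\}$ with $\xi\ge F$. By the
spectral radius formula \cite[Theorem~1.3.1]{Ber90}, we have
$\hF(g)=\min_{\xi\in\mathcal M}\xi(g)$. Let $G=\{g_1,\dots,g_s\}$ be a finite
set of nonzero elements of $B$, with $g_1=b$. The function
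\[
 f(\theta)=\min_{\xi\in\mathcal M}\sum\theta_i\,\xi(g_i)
\]
on $\R_{>0}^s$ is concave and homogeneous, and it is finite by Step~2. If $\xi$
attains the minimum, then $(\xi(g_i))_i$ is a supergradient of $f$ at $\theta$.
Suppose that $f$ is differentiable at $\theta$, and let $\xi_\theta$ attain the
minimum there. We claim that
\begin{equation}\label{e:cartier}
 p\,\xi_\theta(\varphi g)\ge\xi_\theta(g)-(p-1)a
 \qquad\text{whenever }g,\varphi g\in G .
\end{equation}
Put $u=\varphi g$, and for large $m$ let
\[
 c=\prod g_i^{\lfloor m\theta_i\rfloor},\qquad
 b'=g\,u^{p-2}c^{p-1},\qquad z=u^2c .
\]
Then $\varphi(b'z)=z$. If $\xi_m\in\mathcal M$ minimizes $\xi(b')$, then
\eqref{e:fixed} gives $\xi_m(b')\le(p-1)(\xi_m(z)+a)$. After cancellation this
is the inequality \eqref{e:cartier} for $\xi_m$. The vector of exponents of
$b'$, divided by $(p-1)m$, tends to $\theta$. Since $f$ is differentiable at
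$\theta$, the supergradients $(\xi_m(g_i))_i$ tend to $(\xi_\theta(g_i))_i$, and
the claim follows.

By the definition of $F^*$, there are arbitrarily large $m$ with
$f(1,1/m,\dots,1/m)<F^*(b)+1/2$. Choose a point of differentiability $\theta$
close to such a point. As $\xi_\theta(g_i)\ge F(g_i)$, we get
$\xi_\theta(b)\le F^*(b)+1$.

\emph{Step 4: the limit.} Let $v\in\mathcal M$ be a cluster point of these
semivaluations as $G$ increases. Then $v(b)\le F^*(b)+1$, and
$p\,v(\varphi g)\ge v(g)-(p-1)a$ for all $g\in B$. Since $h$ divides $b$, we
have $v(h)<\infty$. By \eqref{e:test}, it follows that $v(g)<\infty$ for all
$g\ne0$. So $v$ extends to a valuation on $K$, and $A(v)\le a$.
\end{proof}

\section{Bounded function fields}\label{s:bounded}

In this section and the next, $S=k$ is an infinite $F$-finite field, so that all
valuations are trivial on $k$. Let $x=(x_1,\dots,x_n)$ be a transcendence basis
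of $K/k$, not necessarily separating. Let $X$ be the normalization of $\PP^n_k$
in $K$, and $H$ the pull-back of the hyperplane at infinity. The \emph{degree}
of a divisor $Z$ on $X$ is $Z\cdot H^{n-1}$. The degree of an element of
$K^\times$ is the degree of its polar divisor.

We say that $(K/k,x,\varphi)$ is \emph{$(N,D)$-bounded} if $\rk K\le N$,
$[K:k(x)]\le D$, and the negative part of $\Delta_\varphi$ on $X$ has degree at
most $D$. Note that $n\le N$, and that every triple is $(N,D)$-bounded for some
integers $N$ and $D$.

\begin{theorem}\label{th:poly}
Let $(K/k,x,\varphi)$ be $(N,D)$-bounded, and let $f_1,\dots,f_s\in K^\times$
have degree at most $D$. Then
\[
 \Sigma:=\{(v(f_1),\dots,v(f_s),a)\in\R^{s+1}\mid
 v\text{ a valuation over }k,\ A(v)\le a\}
\]
is a union of rational polyhedral cones taken from a finite list that depends
only on $p,N,D,s$. Every rational point of $\Sigma$ is obtained from a
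$\Q$-divisorial valuation.
\end{theorem}

The induction on $n$ goes through the following consequence.

\begin{corollary}\label{c:gap}
There is $\eps>0$, depending only on $p,N,D$, with the following property. Let
$(K/k,x,\varphi)$ be $(N,D)$-bounded and let $f$ have degree at most $D$. If
some valuation $v$ satisfies $v(f)<0$ and $A(v)\le\eps|v(f)|$, then some
$\Q$-divisorial valuation $w$ satisfies $w(f)<0$ and $A(w)\le0$.
\end{corollary}

\begin{proof}
Apply the theorem, in the same transcendence degree, with $s=1$. The set
$\{a\mid(-1,a)\in\Sigma\}$ is closed, and there are finitely many possibilities
for its infimum. Take $\eps$ smaller than all the positive ones.
\end{proof}

We begin with a normalization. For real $m\ge0$ let
$V_m:=H^0(X,\lfloor m\rfloor H)\subset K$. The union of the $V_m$ is the
integral closure of $k[x]$ in $K$, and
\begin{equation}\label{e:growth}
 \dim_kV_m\sim[K:k(x)]\,\frac{m^n}{n!}.
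\end{equation}
If $Z$ is an effective integral divisor of degree at most $\delta$, an equation
of its push-forward to $\PP^n$ gives a polynomial $u\in V_\delta$ with
$\divi(u)+\delta H\ge Z$. Applied to polar divisors, this shows that each $f_i$
is a quotient of two elements of $V_D$. Applied to $(p-1)$ times the negative
part of $\Delta_\varphi$, it gives $u\in V_{(p-1)D}$ such that
$\varphi'=\varphi(u\,\cdot)$ satisfies $\Delta_{\varphi'}\ge-DH$. If a prime
divisor $E$ has coefficient $h$ in $H$ and $g\in V_m$, then \eqref{e:iterate}
gives
\[
 \ord_E(\varphi'g)\ge\frac{-mh-(p-1)(1+Dh)}p>-\Big(\frac mp+D\Big)h-1,
\]
and so $\varphi'g\in V_{\lceil m/p\rceil+D}$. By \eqref{e:twist}, $\Sigma$ is a
linear image of the corresponding set for $\varphi'$, $u$, and the numerators
and denominators of the $f_i$. After enlarging $D$ and $s$, we therefore assume
until the end of Section~\ref{s:descent} that
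\begin{equation}\label{e:gauge}
 f_i\in V_D\qquad\text{and}\qquad
 \varphi(V_m)\subset V_{m/p+D}\ \text{ for all }m.
\end{equation}
In particular $\varphi^e(V_m)\subset V_{m/q+2D}$.

A valuation is \emph{monomial in} $y_1,\dots,y_j$ if the initial forms of these
elements are algebraically independent over $k$. For a transcendence basis
$y=(y_1,\dots,y_n)$, we denote by $\Sk(y)$ the space of valuations that are
monomial in $y$, and consider the map
\[
 \rho\colon\Sk(y)\to\R^n,\qquad \rho(v)=(v(y_1),\dots,v(y_n)).
\]
Its fiber over $\alpha$ is the finite nonempty set of extensions to $K$ of the
monomial valuation on $k(y)$ with weights $\alpha$. If $\alpha$ is rational,
these extensions are $\Q$-divisorial.

\begin{lemma}\label{l:open}
The map $\rho$ is proper and open.
\end{lemma}

\begin{proof}
By the Newton polygon of the minimal polynomial of $g\in K^\times$ over $k(y)$,
the function $\alpha\mapsto\min\{v(g)\mid\rho(v)=\alpha\}$ is continuous.
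Applying this to $g$ and $1/g$, we see that $v(g)$ is bounded when $\rho(v)$ is.
Properness follows from Tychonoff's theorem.

Let $v\in\Sk(y)$ and $\alpha_i\to\rho(v)$. We need lifts $v_i$ of the $\alpha_i$
converging to $v$. If $v$ is alone in its fiber, any lifts will do, by
properness. Otherwise, weak approximation gives $g$ with $v(g)<0$ and $v'(g)>0$
at the other points $v'$ of the fiber. Choose $v_i$ over $\alpha_i$ with
$v_i(g)$ minimal. Then $v_i(g)\to v(g)$, so $v$ is the only cluster point of the
$v_i$.
\end{proof}

\begin{lemma}\label{l:cert}
Let $y_1,\dots,y_n\in V_M$ and $M'=npM+2D+1$. For every $\Q$-divisorial
$v\in\Sk(y)$, the supremum defining $A(v)$ is attained by an element $g$ with
$g,\varphi g\in V_{M'}$.
\end{lemma}

\begin{proof}
The graded ring $\gr_vK$ is a finite module over $\gr_vk(y)$. Choose $m_0$ and
elements $b_i\in V_{m_0}$ whose initial forms generate it. For $q=p^{e+1}$, the
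ring $\gr_vK$ is spanned over its $q$-th powers by the initial forms of the
elements $cb_iy^I$ with $c\in k$ and $I<q$. The map $\bar\varphi^{e+1}$ is
nonzero, so it does not kill one of them. The corresponding element
$g=\varphi^e(cb_iy^I)$ satisfies $\bar\varphi(\ini g)\ne0$, which means that $g$
attains the supremum. For large $e$, both $g$ and $\varphi g$ are in $V_{M'}$ by
\eqref{e:gauge}.
\end{proof}

\begin{lemma}\label{l:PL}
Given $M$, there are a complete rational fan in $\R^n$ and a finite set
$\mathcal L$ of rational linear forms, depending only on $p,n,D,M$, with the
following property. Let $y_1,\dots,y_n\in V_M$, let $v\in\Sk(y)$ be
$\Q$-divisorial, and let $\sigma$ be the cone containing $\rho(v)$ in its
relative interior. Then there are forms $\ell_0\in\mathcal L$ and
$\ell_g\in\mathcal L$, for $g\in V_M\setminus0$, such that over every rational
point $\alpha\in\sigma$ there is $v_\alpha\in\Sk(y)$ with
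\[
 v_\alpha(g)=\ell_g(\alpha)\quad(g\in V_M\setminus0),\qquad
 A(v_\alpha)=\ell_0(\alpha),
\]
and $v_\alpha=v$ for $\alpha=\rho(v)$.
\end{lemma}

\begin{proof}
Let $M'$ be as in Lemma~\ref{l:cert}, and let $g\in V_{M'}$ be nonzero.
Polynomials of degree at most $m$ in $g,y_1,\dots,y_n$ lie in $V_{M'm}$. By
\eqref{e:growth}, the irreducible relation $\sum_lP_l(y)g^l=0$ has total degree
at most $D(M')^n$. For any $v'\in\Sk(y)$, two of its terms have the same value.
Hence $v'(g)=\ell(\rho(v'))$ for some $\ell$ in a finite set $\mathcal L_0$ of
rational linear forms depending only on $n$ and $D(M')^n$. Let $\mathcal L$
consist of $\mathcal L_0$ and the forms $(\ell-p\ell')/(p-1)$ with
$\ell,\ell'\in\mathcal L_0$. Choose the fan so that the difference of any two
members of $\mathcal L$ is positive, negative, or zero on the whole relative
interior $\sigma^\circ$ of each cone $\sigma$.

For $g\in V_{M'}\setminus0$, pick $\ell_g\in\mathcal L_0$ with
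$v(g)=\ell_g(\rho(v))$. The condition $v'(g)=\ell_g(\rho(v'))$ is open and
closed on $\rho^{-1}(\sigma^\circ)$. By Lemma~\ref{l:open}, the set defined by
finitely many of these conditions maps onto $\sigma^\circ$, and its closure maps
onto $\sigma$. As the fibers are finite, over each $\alpha\in\sigma$ there is a
valuation $v_\alpha$ satisfying all the conditions. If $\alpha$ is rational,
Lemma~\ref{l:cert} shows that $A(v_\alpha)$ is the maximum of the forms
$(\ell_g-p\ell_{\varphi g})/(p-1)$ at $\alpha$. By the choice of the fan, one of
these forms is maximal on the whole of $\sigma$.
\end{proof}

\section{The descent}\label{s:descent}

We prove Theorem~\ref{th:poly} by induction on $n$. If $n=0$, the only valuation
is the trivial one. From now on $n\ge1$, and we assume the theorem, and hence
Corollary~\ref{c:gap}, in smaller transcendence degree and over all ground
fields.

We use a form of the classical bound for the degree of a nondegenerate variety
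that does not require geometric integrality.

\begin{lemma}\label{l:degree}
Let $\kappa/k$ be a field extension of transcendence degree $j$, generated by a
finite dimensional subspace $U$ containing $1$. Let $U^m$ be the span of the
products of $m$ elements of $U$. Then
\[
 \lim_{m\to\infty}\frac{\dim_kU^m}{m^j}\ge\frac{\dim_kU}{(j+1)!}.
\]
\end{lemma}

\begin{proof}
Considering $\Proj\bigoplus U^m$, it suffices to show that
$h^0(Z,\cO(1))\le(j+1)\deg Z$ for every integral projective $k$-scheme $Z$ of
dimension $j$ with a very ample $\cO(1)$. This is clear for $j=0$. For $j>0$,
after a purely transcendental extension of $k$, the generic hyperplane section
$Z'$ is integral, and $h^0(Z,\cO(1))\le h^0(Z,\cO)+h^0(Z',\cO(1))$. Since
$H^0(Z,\cO)$ is a field whose degree divides $\deg Z$, we conclude by induction.
\end{proof}

The next proposition is the main step. Given a divisorial valuation $v$, we use
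the notation $\bar K$ and $\bar\varphi$ of Section~\ref{s:initial}, and write
$\bar V_m\subset\bar K$ for the $k$-span of the initial forms of the elements of
$V_m$. Then
\[
 \dim_k\bar V_m=\dim_kV_m,\qquad
 \bar\varphi(\bar V_m)\subset\bar V_{m/p+D}.
\]
The field $\bar K$ is the fraction field of $\bigcup\bar V_m$. It is finitely
generated of transcendence degree $n$ over $k$, and $\rk\bar K=\rk K$.

\begin{proposition}\label{p:key}
For every integer $C\ge1$ there is an integer $\theta\ge1$, depending only on
$p,N,D,C$, with the following property. Let $1\le j<n$, $\Lambda\ge D$ and
$\lambda>\theta\Lambda$ be integers. Let $v$ be a divisorial valuation that is
monomial in $y_1,\dots,y_n$, where
\[
 y_1,\dots,y_j\in V_\Lambda,\qquad y_{j+1},\dots,y_n\in V_{C\lambda}.
\]
Assume that $\kappa:=k(\bar V_{\lambda-1})$ is algebraic over
$\kappa_0:=k(\ini y_1,\dots,\ini y_j)$. Then there is a $\Q$-divisorial
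valuation $w$ on $\bar K$ over $\kappa$ such that
\[
 w(\ini y_{j+1})<0\qquad\text{and}\qquad A_{\bar\varphi}(w)\le0.
\]
\end{proposition}

\begin{proof}
Put $d=n-j$ and $z_i=\ini y_{j+i}$, so that $z=(z_1,\dots,z_d)$ is a
transcendence basis of $\bar K/\kappa$. Let $W_m$ be the $\kappa$-span of
$\bar V_{C\lambda m}$. Note that $z_i\in W_1$. The constants $D_1,D_2,D_3$ below
depend only on $p,N,D,C$.

\emph{Step 1: the growth of $W_m$.} The space $U=\bar V_{\lambda-1}$ has
dimension at least $\lambda^n/n!$, because $V_{\lambda-1}$ contains the
polynomials of degree less than $\lambda$. Choose a $\kappa$-basis of $W_m$
inside $\bar V_{C\lambda m}$. Its products with a $k$-basis of
$U^m\subset\kappa$ are linearly independent over $k$, so
\[
 \dim_kU^m\cdot\dim_\kappa W_m\le\dim_kV_{(C+1)\lambda m}.
\]
When we apply Lemma~\ref{l:degree} and \eqref{e:growth}, the factors $\lambda^n$
cancel, and we get
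\begin{equation}\label{e:W}
 \limsup_{m\to\infty}\frac{\dim_\kappa W_m}{m^d}\le D_1:=n!\,D(C+1)^n.
\end{equation}

Regard $\bar K$ as a function field in one variable over
$\kappa(z_2,\dots,z_d)$. For $g\in\bar K^\times$, let $\delta(g)$ be the degree
of the polar divisor of $g$ on the corresponding curve. If nonzero, it equals
$[\bar K:\kappa(g,z_2,\dots,z_d)]$. We claim that, for $\beta>0$ and
$D_2=d^dD_1$,
\begin{equation}\label{e:delta}
 g^m\in W_{\beta m}\text{ for all }m\gg0
 \quad\Longrightarrow\quad\delta(g)\le D_2\beta.
\end{equation}
Indeed, suppose that $\delta(g)>0$, and choose a basis of $\bar K$ over
$\kappa(g,z_2,\dots,z_d)$ inside $\bigcup W_m$. Multiply it by the monomials
$g^{i_1}z_2^{i_2}\cdots z_d^{i_d}$ with $i_1\le m/\beta$ and
$i_2,\dots,i_d\le m$. This gives at least $\delta(g)m^d/\beta$ independent
elements of $W_{dm+O(1)}$, and the claim follows from \eqref{e:W}. In particular
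$[\bar K:\kappa(z)]\le D_2$.

\emph{Step 2: the triple $(\bar K/\kappa,z,\bar\varphi)$ is bounded.} We have
$\kappa=k\kappa^p(U)$ and $[\kappa:\kappa^p]\le p^N$. Hence $\kappa$ is
generated over $k\kappa^p$ by at most $N$ elements of $U$, and is spanned over
$\kappa^p$ by $U^{Np}$. Since $D\le\lambda$, it follows that
\begin{equation}\label{e:Wgauge}
 \bar\varphi(W_m)\subset W_{m/p+N+1}.
\end{equation}

Let $X'$ be the normalization of $\PP^d_\kappa$ in $\bar K$. Let $E$ be a prime
divisor on $X'$, and $\delta_E$ its coefficient in $\Delta_{\bar\varphi}$. We
claim that $\ord_E(g)\le\delta_E$ for some $g\in W_a$, where $a=d+2N+3$. Set
$z_0=1$, and choose $l$ with $\ord_E(z_l)$ minimal, so that $\ord_E(z_l)\le0$.
The integral closure $\cO$ of $\kappa[z_0/z_l,\dots,z_d/z_l]$ in $\bar K$ is the
ring of an affine chart meeting $E$. Let $b_i$ be finitely many module
generators of $\cO$ over this polynomial ring, and choose $g_0\ne0$ and $m_0$
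with $g_0b_i\in W_{m_0}$. The ring $\cO$ is spanned over its $q$-th powers by
elements $cb_i\mu$, where $c\in\kappa$ and $\mu$ is a monomial with exponents
less than $q$ in the $d$ variables of the chart. We have
$g_0cb_i\mu\in z_l^{-dq}W_{m_0+dq}$. By \eqref{e:Wgauge}, for large $e$ the
$\cO$-module $\bar\varphi^e(g_0\cO)$ is generated by elements of $z_l^{-d}W_a$.
Localizing at $E$ and using \eqref{e:dvr} proves the claim.

Since $\kappa$ is infinite, a single $g\in W_a$ works for the finitely many $E$
with $\delta_E<0$. The negative part of $\Delta_{\bar\varphi}$ is then bounded
by the polar divisor of $g$. By \eqref{e:W}, the irreducible relation between
$g$ and $z$ over $\kappa$ has total degree $r\le d!\,D_1a^d$. The poles of $g$
over $\mathbb A^d$ are bounded by the zeros of the leading coefficient of this
relation. By the Newton polygon, those at infinity are bounded by $r$ times the
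pull-back of the hyperplane. So $g$ has degree at most $2rD_2$. We conclude that
$(\bar K/\kappa,z,\bar\varphi)$ is $(N,D_3)$-bounded, and that $z_1$ has degree
at most $D_3$, for a suitable $D_3$.

\emph{Step 3: a valuation of small log discrepancy.} We now use the smaller
field $\kappa_0$. On the ring $B=\bigcup_m\kappa_0\bar V_m$, define the
filtration
\[
 F(g):=-\min\{m\mid g\in\kappa_0\bar V_m\}\qquad(g\ne0),
\]
where $\kappa_0\bar V_m$ denotes the $\kappa_0$-span. The field $\kappa_0$ is
spanned over $\kappa_0^p$ by elements of $\bar V_{pj\Lambda}$. Hence
$\bar\varphi(\kappa_0\bar V_m)\subset\kappa_0\bar V_{m/p+j\Lambda+D}$, and $F$
has slope at most $2n\Lambda$.

By \eqref{e:delta}, every nonzero $g\in B$ satisfies
$\hF(g)\le-\lambda\,\delta(g)/D_2$. Since
$\delta(b^mg)\ge m\,\delta(b)-\delta(g)$, the same bound holds for $F^*$. Apply
Proposition~\ref{p:filt} with $b=z_1^mb_0$. We obtain a valuation $w\ge F$ with
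$A_{\bar\varphi}(w)\le2n\Lambda$ and
\[
 m\,w(z_1)+F(b_0)\le w(b)\le-\frac\lambda{D_2}\big(m-\delta(b_0)\big)+1.
\]
For large $m$ this gives $w(z_1)\le-\lambda/(2D_2)$. The valuation $w$ is
nonnegative on the field $\kappa_0$, so it is trivial on $\kappa_0$ and on its
algebraic extension $\kappa$. Finally,
\[
 A_{\bar\varphi}(w)\le\frac{4nD_2}\theta\,|w(z_1)|.
\]
As $d<n$, Step~2 allows us to apply Corollary~\ref{c:gap} to
$(\bar K/\kappa,z,\bar\varphi)$ and $z_1$. This proves the proposition for any
$\theta\ge4nD_2/\eps$.
\end{proof}

\begin{proposition}\label{p:descent}
For $1\le j\le n$ there is an integer $C_j\ge1$, depending only on $p,N,D$, with
the following property. Let $\Lambda\ge D$ be an integer and
$G\subset V_\Lambda\setminus0$ a finite set. Let $v$ be a $\Q$-divisorial
valuation that is monomial in $y_1,\dots,y_j\in G$, with $v(y_1)\ne0$. Then
there are $y_{j+1},\dots,y_n\in V_{C_j\Lambda}$ and a $\Q$-divisorial valuation
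$v'\in\Sk(y_1,\dots,y_n)$ such that
\[
 v'|_G=v|_G\qquad\text{and}\qquad A(v')\le A(v).
\]
\end{proposition}

\begin{proof}
We use descending induction on $j$, starting from $C_n=1$. Let $j<n$, let
$\theta$ be given by Proposition~\ref{p:key} for $C=C_{j+1}$, and put
$C_j=\theta C$. We may assume that $x_1,\dots,x_n\in G$.

Let $\mathcal V$ be the set of $\Q$-divisorial valuations $v'$ that are monomial
in $y_1,\dots,y_j$ and satisfy $v'|_G=v|_G$ and $A(v')\le A(v)$. Let $\lambda$
be the least integer such that some member of $\mathcal V$ is monomial in
$y_1,\dots,y_{j+1}$ for some $y_{j+1}\in V_\lambda$. It exists because
$v\in\mathcal V$ and $\gr_vK$ has transcendence degree $n$. If
$\lambda\le\theta\Lambda$, we conclude by the case $j+1$, with $\theta\Lambda$
in place of $\Lambda$. We assume that $\lambda>\theta\Lambda$ and derive a
contradiction.

Fix $y_{j+1}$ as above, and let $\mathcal V'\ne\emptyset$ be the set of members
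of $\mathcal V$ that are monomial in $y_1,\dots,y_{j+1}$. We claim that
$v'(y_{j+1})$ attains a minimum on $\mathcal V'$. It is bounded below, because
$y_{j+1}$ is integral over $k[x]$ and the values $v'(x_i)$ are fixed. Apply the
case $j+1$ to $\lambda$ and $G\cup\{y_{j+1}\}$. It shows that every value of
$v'(y_{j+1})$ on $\mathcal V'$ is attained by a member of
$\mathcal V'\cap\Sk(y_1,\dots,y_n)$, for some
$y_{j+2},\dots,y_n\in V_{C\lambda}$. Lemma~\ref{l:PL}, with $M=C\lambda$, places
this member in a family $v_\alpha$. We have $v_\alpha\in\mathcal V'$ for all
rational points of the rational polyhedron
\[
 \{\alpha\in\sigma\mid \ell_g(\alpha)=v(g)\text{ for }g\in G,\quad
 \ell_0(\alpha)\le A(v)\}.
\]
Only finitely many polyhedra arise in this way, and on each of them
$\alpha_{j+1}$ attains its minimum at a rational point. This proves the claim.
It also shows that the minimum is attained by some $v'\in\Sk(y_1,\dots,y_n)$
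with $y_{j+2},\dots,y_n\in V_{C\lambda}$.

Take initial forms with respect to $v'$. By the minimality of $\lambda$, the
space $\bar V_{\lambda-1}$ is algebraic over $k(\ini y_1,\dots,\ini y_j)$. Let
$w$ be given by Proposition~\ref{p:key}. Rescaling, we may assume that $v'$ has
value group $\Z$. By \eqref{e:restrict} and Lemma~\ref{l:discrete}, the
restriction of $w$ to the residue field of $v'$ is $\Q$-divisorial. Apply
Lemma~\ref{l:perturb} to this restriction with parameter $s/(1+s\,w(T))$, and
multiply the resulting valuation by $1+s\,w(T)$. Using \eqref{e:restrict} again,
we get for small rational $s>0$ a $\Q$-divisorial valuation $v''$ with
\[
 v''(g)=v'(g)+s\,w(\ini g)\quad(g\in G\cup\{y_{j+1}\}),\qquad
 A(v'')\le A(v')+sA_{\bar\varphi}(w)\le A(v').
\]
Since $G\subset V_{\lambda-1}$ and $w$ is trivial on $\kappa$, we have
$v''|_G=v|_G$. Since moreover $w(\ini y_{j+1})\ne0$, the valuation
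$g\mapsto(v'(g),w(\ini g))$ is monomial in $y_1,\dots,y_{j+1}$. It is equivalent
to the composite valuation of Lemma~\ref{l:perturb}, so $v''$ is also monomial
in these elements. Thus $v''\in\mathcal V'$ and $v''(y_{j+1})<v'(y_{j+1})$,
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:poly}]
Let $\Lambda=np+2D+1$ and $M=C_1\Lambda$. We claim that for every
$\Q$-divisorial $v$ there are $y_1,\dots,y_n\in V_M$ and a $\Q$-divisorial
$v'\in\Sk(y)$ with $v'(f_i)=v(f_i)$ for all $i$ and $A(v')\le A(v)$. If
$v(y_1)\ne0$ for some nonzero $y_1\in V_\Lambda$, this is
Proposition~\ref{p:descent} with $j=1$. Otherwise $v(f_i)=0$ for all $i$.
Lemma~\ref{l:cert}, applied to the trivial valuation and $y=x$, gives nonzero
elements $g,\varphi g\in V_\Lambda$, and hence $A(v)\ge0$. In this case we take
$v'$ to be trivial.

Apply Lemma~\ref{l:PL} to all the valuations $v'$ so obtained, and let $\Sigma'$
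be the union of the resulting cones
\[
 \{(\ell_{f_1}(\alpha),\dots,\ell_{f_s}(\alpha),a)\mid
 \alpha\in\sigma,\ a\ge\ell_0(\alpha)\}.
\]
They belong to a finite list depending only on $p,N,D,s$, and their rational
points come from $\Q$-divisorial valuations. The properness of $\rho$ and the
lower semicontinuity of $A$ give $\Sigma'\subset\Sigma$. Conversely, $\Sigma'$
is closed, and by the claim and homogeneity it contains all points of $\Sigma$
coming from trivial or divisorial valuations. Hence $\Sigma\subset\Sigma'$ by
Proposition~\ref{p:approx}.
\end{proof}

\section{The formal case}\label{s:formal}

We return to an arbitrary Noetherian domain $S$. Fix
$f_1,\dots,f_s\in K^\times$ and a function $\chi\colon\R^s\to\R$ that is linear,
with real coefficients, on each cone of a complete rational fan. Set
\[
 \tA(v):=A_\varphi(v)+\chi(v(f_1),\dots,v(f_s)).
\]

\begin{proposition}\label{p:attain}
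If $\tA(v)\le0$ for a nontrivial valuation $v$ over $S$, then $\tA(v')\le0$ for
a divisorial valuation $v'$ over $S$.
\end{proposition}

\begin{proof}
Let $\cO$ be the local ring at the center of $v$ on a normal $S$-algebra of
finite type with fraction field $K$. By Lemma~\ref{l:discrete}, it suffices to
find a discrete $v'$ dominating $\cO$ with $\tA(v')\le0$. By
Lemma~\ref{l:complete}, we may assume that $\cO$ is complete. By the
Cohen--Gabber theorem \cite[Expos\'e~VI, Th\'eor\`eme~2.1.1]{ILO}, $\cO$ is then
finite and generically separable over a subring $k[\![x_1,\dots,x_n]\!]$, where
$k$ is a coefficient field. Let $z\in\cO$ be a primitive element, and
$Q\in k[\![x]\!][Z]$ its monic minimal polynomial.

The $x_i$ together with a $p$-basis of $k$ form a $p$-basis of $K$. By
\eqref{e:twist}, after changing the $f_i$ and $\chi$, we may assume that
$\varphi=\cC$ is the Cartier map of this $p$-basis, and that $f_i=P_i(z)$ with
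$P_i\in k[\![x]\!][Z]$. We may also assume that $x_1,\dots,x_n$ and
$\partial Q/\partial Z$ are among the $P_i$. Choose $\eta>0$ and $M$ such that
\begin{equation}\label{e:hensel}
 v(x_i)>\eta\quad\text{and}\quad v(P_i(z))<M\qquad\text{for all }i,
\end{equation}
and an integer $l$ with $l\eta>2M$. Let $Q^\flat,P_i^\flat\in k[x][Z]$ be the
truncations modulo $(x)^l$.

By Hensel's lemma, $Q^\flat$ has a simple root $z^\flat\in K_v$ with
$v(z-z^\flat)>M$. Hence $v(P_i^\flat(z^\flat))=v(P_i(z))$. The field
$K^\flat=k(x,z^\flat)$ is finite and separable over $k(x)$, so it has the same
$p$-basis as $K$. By Lemma~\ref{l:complete}, we have
$A_\cC(v|_{K^\flat})\le A_\cC(v)$.

Let $\Sigma$ be the set attached by Theorem~\ref{th:poly} to $K^\flat/k$, $\cC$,
and the functions $P_i^\flat(z^\flat)$. The point
$(v(f_1),\dots,v(f_s),A(v))$ lies in the relative interior of a rational cone
contained in $\Sigma$ on which $a+\chi$ is linear. Since $a+\chi\le0$ at this
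point, the function either vanishes on the cone or is negative at points
arbitrarily close to it. In both cases there are arbitrarily close rational
points of $\Sigma$ where $a+\chi\le0$. We thus get a $\Q$-divisorial valuation
$v^\flat$ on $K^\flat$ satisfying the analogue of \eqref{e:hensel} and
\[
 A_\cC(v^\flat)+\chi\big(v^\flat(P_1^\flat(z^\flat)),\dots,
 v^\flat(P_s^\flat(z^\flat))\big)\le0.
\]

Let $\Omega$ be the completion of $K^\flat$ at $v^\flat$. By
Lemma~\ref{l:complete}, applied to $k[x]_{(x)}$, the ring $k[\![x]\!]$ embeds in
$\Omega$. Hensel's lemma now gives a root $z'\in\Omega$ of $Q$ with
$v^\flat(z'-z^\flat)>M$, and hence an embedding $K\subset\Omega$ sending $z$ to
$z'$. The induced valuation $v'$ on $K$ is discrete, dominates $\cO$, and
satisfies $v'(f_i)=v^\flat(P_i^\flat(z^\flat))$. As $K$ and $\Omega$ have the
same $p$-basis, $A_\cC(v')\le A_\cC(v^\flat)$. Therefore $\tA(v')\le0$.
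\end{proof}

\begin{corollary}\label{c:uniform}
Suppose that $\tA(v)>0$ for all divisorial valuations $v$ over $S$. Then for
every $g\in K^\times$ there is $\eps>0$ such that $\tA(v)\ge\eps|v(g)|$ for all
valuations $v$ over $S$.
\end{corollary}

\begin{proof}
We may assume that $K=\Frac S$. By Proposition~\ref{p:attain}, $\tA$ is positive
on all nontrivial valuations over $S$. Choose a nonzero $h\in S$ such that
$S[1/h]$ is regular, $\varphi$ generates its $p^{-1}$-linear maps, and $g$ and
the $f_i$ are units in it. Then $|v(g)|$ and $|v(f_i)|$ are bounded by a fixed
multiple of $v(h)$.

If the assertion fails, there are valuations $v_i$ over $S$ with $v_i(h)=1$ and
$\tA(v_i)\to0$. The numbers $A(v_i)$ are then bounded. For every nonzero
$b\in S$, some $\varphi^e(bS)$ contains a power of $h$, so the numbers $v_i(b)$
are bounded by \eqref{e:iterate}. Hence the $v_i$ have a cluster point $v$ which
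is a valuation over $S$. It satisfies $v(h)=1$ and, by lower semicontinuity,
$\tA(v)\le0$. This is a contradiction.
\end{proof}

\section{Log canonical places}\label{s:places}

From now on, $(R,\fm)$ is the local ring of a smooth $n$-dimensional variety
over an algebraically closed field at a closed point, or the completion of such
a ring. We fix parameters $x=(x_1,\dots,x_n)$, and take $K=\Frac R$ and
$\varphi=\cC_x$. If $g\in R\setminus\fm^{[q]}$, then $\varphi^e(gR)=R$. So by
\eqref{e:iterate}, every valuation $v$ over $R$ satisfies
\begin{equation}\label{e:izumi}
 v(g)\le(q-1)A(v)\qquad\text{for }g\in R\setminus\fm^{[q]}.
\end{equation}
Given an $\R$-ideal $\fa=\prod\fa_l^{c_l}$, we put
$\tA(v)=A(v)-\sum c_lv(\fa_l)$. By Proposition~\ref{p:approx}, this function is
nonnegative on the divisorial valuations over $R$ if and only if it is
nonnegative on all valuations over $R$. In this case $(R,\fa)$ is \emph{log
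canonical}.

\begin{lemma}\label{l:sum}
Let $v_1,v_2$ be valuations over $R$ of finite log discrepancy. Then there is a
valuation $v$ over $R$ with $v(g)\ge v_1(g)+v_2(g)$ for all $g\in R$ and
$A(v)\le A(v_1)+A(v_2)$.
\end{lemma}

\begin{proof}
Let $F(g)$ be the supremum of the numbers $\mu$ such that $g$ belongs to the
ideal
\[
 \sum_{\mu_1+\mu_2=\mu}\{f\in R\mid v_1(f)\ge\mu_1,\ v_2(f)\ge\mu_2\}.
\]
By \eqref{e:izumi}, this ideal is contained in any given $\fm^{[q]}$ once $\mu$
is large. So $F$ is finite on nonzero elements, and it is a filtration. Applying
\eqref{e:iterate} to each summand shows that $F$ has slope at most
$A(v_1)+A(v_2)$. Now use Proposition~\ref{p:filt}.
\end{proof}

\begin{proposition}\label{p:dichotomy}
Suppose that $(R,\fa)$ is log canonical. Then either $\tA(v)=0$ for a divisorial
valuation $v$ centered at $\fm$, or $(R,\fa\,\fm^\eps)$ is log canonical for
some $\eps>0$.
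\end{proposition}

\begin{proof}
Fix finitely many nonzero generators of each $\fa_l$. We construct fields $L_i$,
finitely generated over the fraction field of the image of $R$, with Cartier
maps $\psi_i$, finite sets $G_{i,l}\subset L_i^\times$, and functions
\[
 \tA_i(w)=A_{\psi_i}(w)-\sum_lc_l\min w(G_{i,l}).
\]
All valuations on $L_i$ are taken over the image of $R$. Start with $L_0=K$,
$\psi_0=\varphi$, and the chosen generators. If there is a divisorial valuation
$w_i$ on $L_i$ with $\tA_i(w_i)=0$, scale it to have value group $\Z$. Let
$L_{i+1}$ be its residue field, $\psi_{i+1}$ the residue of $\psi_i$, and
$G_{i+1,l}$ the set of $\bar g$ for those $g\in G_{i,l}$ with $w_i(g)$ minimal.
The $p$-rank drops at each step, so the process stops at some $L_r$.

If $w$ is $\Q$-divisorial on $L_{i+1}$, then Lemma~\ref{l:perturb} gives
divisorial valuations $v_s$ on $L_i$ with $\tA_i(v_s)=s\tA_{i+1}(w)$. Moreover,
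$v_s$ is positive on the image of $\fm$ if $w$ is. The first fact shows by
induction that every $\tA_i$ is nonnegative on divisorial valuations. Hence
$\tA_r$ is positive on them.

Suppose that $\fm$ maps to zero in $L_r$. Then some $w_i$ is positive on the
image of $\fm$. Applying the previous paragraph $i$ times, we get a divisorial
valuation $v$ on $K$, centered at $\fm$, with $\tA(v)=0$.

Otherwise, some $f\in\fm$ has nonzero image $\bar f\in L_r$. By
Corollary~\ref{c:uniform}, there is $\eps>0$ such that
$\tA_r(w)\ge\eps\,w(\bar f)$ for all valuations $w$ on $L_r$. We show that
$\tA(v)\ge\eps\,v(\fm)$ for every valuation $v$ over $R$ with $A(v)<\infty$.

Let $\nu\colon K^\times\to\Z^r$ be the composite of $w_0,\dots,w_{r-1}$. It is
admissible, the residue of $\varphi$ along $\nu$ is $\psi_r$, and by
construction
\begin{equation}\label{e:flag}
 A(\nu)=\sum_lc_l\,\nu(\fa_l)\qquad\text{in }\R^r.
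\end{equation}
The ring $B=\gr_\nu R$ is stable under $\bar\varphi$. Its fraction field
$\bar K=L_r(T)$ is finitely generated over the fraction field of its degree zero
part, which is a quotient of $R$. So $B$ satisfies the assumptions of
Section~\ref{s:filt}. For a nonzero homogeneous $b\in B$, put
\[
 F(b):=\sup\{v(g)\mid g\in R,\ \ini_\nu(g)=b\},
\]
and extend $F$ to $B$ by taking the minimum over homogeneous components. The
lifts $g$ of $b$ form a nonzero coset of an ideal of $R$. By Krull's
intersection theorem this coset misses $\fm^{[q]}$ for some $q$, so
$F(b)<\infty$ by \eqref{e:izumi}. Thus $F$ is a filtration. If
$\bar\varphi(b)\ne0$, then $\varphi$ maps lifts of $b$ to lifts of
$\bar\varphi(b)$. Hence $F$ has slope at most $A(v)$.

Proposition~\ref{p:filt} gives a valuation $\tilde w\ge F$ on $\bar K$ with
$A_{\bar\varphi}(\tilde w)\le A(v)$. Put $w=\tilde w|_{L_r}$ and
$\tau=\tilde w(T)\in\R^r$. Then $w$ is nonnegative on the image of $R$, and
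$w(\bar f)\ge v(\fm)$. The inequality $\tilde w\ge F$ and \eqref{e:restrict}
give
\[
 \min w(G_{r,l})+\nu(\fa_l)\cdot\tau\ge v(\fa_l),\qquad
 A_{\psi_r}(w)+A(\nu)\cdot\tau\le A(v).
\]
By \eqref{e:flag} the terms in $\tau$ cancel, and we obtain
$\tA(v)\ge\tA_r(w)\ge\eps\,v(\fm)$.
\end{proof}

\section{Limits of thresholds}\label{s:limits}

Given ideals $\fa_1,\dots,\fa_s\subset R$, possibly zero, we define a function
on $\R_{\ge0}^s$ by
\[
 \Phi(\sigma):=\inf\{A(v)\mid v\text{ over }R,\ v(\fm)\ge1,\
 v(\fa_l)\ge\sigma_l\text{ for all }l\}.
\]
It is nonnegative by \eqref{e:basis}, and finite because multiples of $\ord_\fm$
are allowed. By Lemma~\ref{l:complete}, it does not change under completion. We
agree that a pair in which the zero ideal has positive exponent is not log
canonical.

\begin{lemma}\label{l:Phi}
The function $\Phi$ has the following properties.
\begin{enumerate}
\item It is convex.
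\item For $c\in\R_{>0}^s$, the pair $(R,\prod\fa_l^{c_l})$ is log canonical if
and only if $\Phi(\sigma)\ge c\cdot\sigma$ for all $\sigma$.
\item For an integer $d\ge1$, the restriction of $\Phi$ to $[0,d]^s$ depends
only on the ideals $\fa_l+\fm^d$. It belongs to a finite set of functions
depending only on $p,n,s,d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma~\ref{l:sum} and homogeneity. In (2), necessity is
clear, and so is the case of a zero ideal. If $\tA(v_1)<0$, apply
Lemma~\ref{l:sum} with $v_2$ a small multiple of $\ord_\fm$. This gives $v$ with
$\tA(v)<0$ and $v(\fm)>0$, and rescaling $v$ proves sufficiency. The first
assertion of (3) holds because $v(\fm^d)\ge d$. For the second we may take
$R=k[x]_{(x)}$. Each $\fa_l+\fm^d$ is generated by a bounded number of
polynomials of degree at most $d$, and we apply Theorem~\ref{th:poly} to these
polynomials and $x_1,\dots,x_n$.
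\end{proof}

We now use the limits of ideals introduced in \cite{dFM09}. Let $k_i$ be a
sequence of algebraically closed fields of characteristic $p$, let
$R_i=k_i[\![x_1,\dots,x_n]\!]$, and let $\fa_{i,1},\dots,\fa_{i,s}\subset R_i$
be ideals, with associated function $\Phi_i$. Fix a nonprincipal ultrafilter on
the set of indices; the expression ``almost all'' refers to it. The ultraproduct
$k$ of the $k_i$ is algebraically closed of characteristic $p$.

For each $d$, the ultraproduct of the $(\fa_{i,l}+\fm^d)/\fm^d$ is an ideal of
$k[x]/\fm^d$. These ideals form a surjective inverse system, so they are the
images of a single ideal $\fa_l\subset R:=k[\![x]\!]$. Let $\Phi$ be the
function associated with $\fa_1,\dots,\fa_s$.

\begin{lemma}\label{l:transfer}
Fix an integer $d\ge1$.
\begin{enumerate}
\item Let $E$ be a prime divisor over $R$ centered at $\fm$. For almost all $i$
there is a prime divisor $E_i$ over $R_i$, centered at the maximal ideal, with
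$A(E_i)=A(E)$ and $\ord_{E_i}(\fa_{i,l}+\fm^d)=\ord_E(\fa_l+\fm^d)$ for all $l$.
\item For almost all $i$, we have $\Phi_i=\Phi$ on $[0,d]^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{l:complete}, we can work with valuations on polynomial rings that
are centered at the origin.

Realize $E$ as a smooth divisor $\{t=0\}$ on a smooth affine variety $Y$ with a
birational morphism to $\mathbb A^n_k$. Shrinking $Y$, we may assume that the
Jacobian of this morphism, the $x_j$, and polynomial generators of the ideals
$\fa_l+\fm^d$ are units times powers of $t$. These data and properties spread
out over a finitely generated $\mathbb F_p$-subalgebra of $k$. Representatives
of generators of this algebra define a homomorphism to $k_i$ for almost all $i$,
and the specialized generators generate $\fa_{i,l}+\fm^d$ for almost all $i$.
The corresponding fibers give (1).

By Lemma~\ref{l:Phi}(3), almost all $\Phi_i$ restrict to the same function
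$\Psi$ on $[0,d]^s$. Proposition~\ref{p:approx} and a small rescaling show that
$\Phi$ is an infimum over divisorial valuations. Thus (1) gives $\Psi\le\Phi$.

Conversely, fix $\sigma\in[0,d]^s$ and $\eps>0$. For almost all $i$, choose
$v_i$ as in the definition of $\Phi_i(\sigma)$ with
$A(v_i)\le\Psi(\sigma)+\eps$. A nonzero $g\in k[x]$ is represented by nonzero
polynomials $g_i\in k_i[x]$ of bounded degree. By \eqref{e:izumi}, the limit
$v(g)$ of the $v_i(g_i)$ along the ultrafilter is finite. This defines a
valuation with $v(\fm)\ge1$ and $v(\fa_l+\fm^d)\ge\sigma_l$. Since $\cC_xg$ is
represented by the $\cC_xg_i$, we have $A(v)\le\Psi(\sigma)+\eps$. Hence
$\Phi\le\Psi$.
\end{proof}

\begin{theorem}\label{th:stable}
Let $c\in\R_{>0}^s$.
\begin{enumerate}
\item If $c_i\to c$ and $(R_i,\prod_l\fa_{i,l}^{c_{i,l}})$ is log canonical for
all $i$, then $(R,\prod_l\fa_l^{c_l})$ is log canonical.
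\item If $(R,\prod_l\fa_l^{c_l})$ is log canonical, then
$(R_i,\prod_l\fa_{i,l}^{c_l})$ is log canonical for almost all $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
In (1), for each $\sigma$ we have
$\Phi(\sigma)=\Phi_i(\sigma)\ge c_i\cdot\sigma$ for almost all $i$. We conclude
by Lemma~\ref{l:Phi}(2).

In (2), let $\mu\ge0$ be the infimum of $\tA(v)$ over the valuations with
$v(\fm)=1$. The pair $(R,\fm^\mu\prod\fa_l^{c_l})$ is log canonical, and ceases
to be so if $\mu$ is increased. By Proposition~\ref{p:dichotomy}, the infimum is
attained by a valuation $v_0$. It follows that $\Phi(\sigma)-c\cdot\sigma\ge\mu$
for all $\sigma$, with equality at $\sigma_0=(v_0(\fa_l))_l$.

Choose $d$ larger than all coordinates of $\sigma_0$. By
Lemma~\ref{l:transfer}, for almost all $i$ the function
$\Phi_i(\sigma)-c\cdot\sigma$ on $\R^s_{\ge0}$ has a local minimum at
$\sigma_0$, with value $\mu\ge0$. Since this function is convex, the minimum is
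global. Lemma~\ref{l:Phi}(2) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:A}]
Suppose that the thresholds $t_i=\lct_{x_i}(X_i,\fa_i;\fb_i)$ are strictly
increasing, where $X_i$ is smooth and $x_i$ is a closed point. We may assume
that $t_1>0$. By Lemma~\ref{l:Phi}(2), we can pass to the completed local rings
$R_i$. We discard the factors equal to the unit ideal.

Testing with $\ord_\fm$ shows that the sum of the exponents of
$\fa_i\fb_i^{t_i}$ is at most $n$. As $I$ has a positive minimum, the number of
factors, their exponents, and the $t_i$ are all bounded. After passing to a
subsequence, $\fa_i$ and $\fb_i$ have a constant number of factors, and each of
their exponents is nondecreasing in $i$. Let $t=\lim t_i$, and let $c$ be the
limit of the vectors of exponents of $\fa_i\fb_i^{t_i}$. By the two parts of
Theorem~\ref{th:stable}, for almost all $i$ the factors of $\fa_i\fb_i$, taken
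with exponents $c$, define a log canonical pair. The exponents of $\fa_i\fb_i^t$
are at most $c$. Hence $t_i\ge t$ for almost all $i$, a contradiction.

If the $t_i$ are strictly increasing global thresholds, there are closed points
at which the local thresholds lie in $[t_i,t_{i+1})$. This reduces to the
previous case and proves (1).

For (2) we use inversion of adjunction in arbitrary characteristic \cite{IR}.
Let $X$ be a normal local complete intersection of codimension $r$ in a smooth
variety $Y$, with ideal $I_X$. Let $\fb$ be a nonzero ideal on $X$, and
$\tilde\fb$ its preimage in $\cO_Y$. Then
\[
 \mld(W;X,\fb^t)=\mld(W;Y,I_X^r\,\tilde\fb^t)
\]
for every $t\ge0$ and every proper closed subset $W\subset X$. If $(X,\fb^t)$ is
not log canonical, then both sides are negative for some $W$. By
Lemma~\ref{l:Phi}(2) and Proposition~\ref{p:approx} on $Y$, we can take $W$ to
be a closed point.

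So, given strictly increasing thresholds $t_i$ of ideals $\fb_i$ on varieties
$X_i$ as in (2), there are closed points $x_i$ and numbers $t_i'<t_{i+1}$ with
$\mld(x_i;X_i,\fb_i^{t_i'})<0$. Embed a neighborhood of $x_i$ in a smooth
variety $Y_i$ with minimal codimension $r_i$. The formula gives
\[
 t_i\le\lct_{x_i}(Y_i,I_{X_i}^{r_i};\tilde\fb_i)<t_{i+1},
\]
where the factor $I_{X_i}^{r_i}$ is omitted if $r_i=0$. Since
$I_{X_i}\subset\fm_{x_i}^2$, log canonicity forces $2r_i\le n+r_i$. Thus $r_i$
is constant along a subsequence, and we contradict (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
Clearly (1) implies (2), and (1) implies (3) by Zhu's formula
$\lct(X,\fa)=\inf_m\operatorname{codim}(Y_m,X_m)/(m+1)$
\cite[Theorem~B]{Zhu}.

Suppose that there is no $\ell$ for which (2) implies (1). Completing at
suitable closed points, we get ideals $\fa_i\subset R_i$ such that
$(R_i,\fa_i^t)$ is not log canonical, although $A(E)\ge t\ord_E(\fa_i)$ for all
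$E$ centered at the maximal ideal with $A(E)\le i$. Let $\fa\subset R$ be the
limit ideal. By Theorem~\ref{th:stable}(2), the pair $(R,\fa^t)$ is not log
canonical. By Lemma~\ref{l:Phi}(2) and Proposition~\ref{p:approx}, there are an
integer $d$ and a prime divisor $E$ centered at $\fm$ with
$A(E)<t\ord_E(\fa+\fm^d)$. Lemma~\ref{l:transfer}(1) gives divisors $E_i$ with
$A(E_i)=A(E)<t\ord_{E_i}(\fa_i)$ for almost all $i$. This is a contradiction
when $i\ge A(E)$.

It remains to see that (3) implies (2). Suppose that $A(E)\le\ell$ and
$A(E)<t\ord_E(\fa)$. Put $m=\lfloor A(E)/t\rfloor$, so that $m\le\ell/t$ and
$m+1\le\ord_E(\fa)$. Let $\alpha\in X_\infty$ be the maximal divisorial arc of
$\ord_E$. Its truncation $\alpha_m$ lies in $Y_m$. By \cite{dFD}, the embedding
dimension and the jet codimension of $\alpha$ are both equal to $A(E)$. The jet
codimension is the limit of the nondecreasing sequence
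$(j+1)n-\dim\overline{\{\alpha_j\}}$, and therefore
\[
 \dim Y_m\ge\dim\overline{\{\alpha_m\}}\ge(m+1)n-A(E)>(m+1)(n-t).
\]
So (3) fails.
\end{proof}

\end{document}
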